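\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ac}{\mathcal A^c}
\newcommand{\Si}{\Sigma}
\newcommand{\tS}{\tilde\Sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{Vol}}

\begin{document}
\title{\textbf{Infinitely many closed embedded CMC hypersurfaces\\ for every positive mean curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that a closed Riemannian manifold of dimension $3\le n+1\le7$ contains, for every $c>0$, infinitely many closed, connected, embedded hypersurfaces of constant mean curvature $c$. Nothing is assumed about the metric. This replaces Dey's lower bound $\gamma_0c^{-1/(n+1)}$ by infinity and proves Zhou's twin bubble conjecture. In higher dimensions we reach the same conclusion if there is a smooth nondegenerate closed minimal hypersurface; without this hypothesis we improve Dey's bound to $\gamma c^{-1/n}$.
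\end{abstract}

\section{Introduction}

The boundary of a region $\Omega$ has constant mean curvature $c$ (is $c$-CMC) exactly when $\Omega$ is a critical point of $\ac(\Omega)=\mathcal H^n(\partial\Omega)-c\vol(\Omega)$. For $c=0$ such hypersurfaces are plentiful. Almgren, Pitts \cite{Pi} and Schoen--Simon \cite{SS} found a closed minimal hypersurface in each closed manifold $(M^{n+1},g)$, and Marques--Neves \cite{MN1} and Song \cite{So} found infinitely many when $3\le n+1\le7$.

For $c>0$ the symmetry $\Omega\mapsto M\setminus\Omega$ behind these multiplicity results is lost. Zhou and Zhu \cite{ZZ} constructed one almost embedded $c$-CMC hypersurface for each $c$. Dey \cite{De} constructed at least $\gamma_0c^{-1/(n+1)}$ of them, in all dimensions and with a singular set of codimension $7$. Pacard and Xu \cite{PX} obtained several for large $c$. Zhou's \emph{twin bubble conjecture} \cite{Zh} asks for two for every $c>0$ when $3\le n+1\le 7$; see \cite[Conjecture 1.8]{MZ} and \cite[Conjecture 1.2]{Ta}. Gaspar and Marx-Kuo \cite{GM} conjectured that every smooth function is the mean curvature of infinitely many hypersurfaces. They proved this for certain functions vanishing on a strictly stable minimal hypersurface. Mazurowski and Zhou \cite{MZ} found infinitely many half-volume CMC hypersurfaces for generic metrics, but with no control of $c$.

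We show that there are infinitely many for each $c$, and that they can be taken embedded.

\begin{thm}\label{main}
Let $(M^{n+1},g)$ be closed, $3\le n+1\le7$, and let $c>0$. There are domains $\Omega_1,\Omega_2,\dots$ whose boundaries are pairwise distinct, smooth, connected, embedded hypersurfaces of mean curvature $c$ with respect to the inward normal. Moreover $\vol(\Omega_j)\to0$, and $\partial\Omega_j$ converges as a varifold to twice a closed connected minimal hypersurface.
\end{thm}

The restriction on the dimension is used only to find the minimal hypersurface.

\begin{thm}\label{nondeg}
Let $(M^{n+1},g)$ be closed, $n+1\ge3$, and let $\Si\subset M$ be a smooth, closed, connected, embedded minimal hypersurface without nonzero Jacobi fields. Then the conclusion of Theorem \ref{main} holds for every $c>0$, with limit $2\Si$.
\end{thm}

For $n+1\ge8$ min-max hypersurfaces may be singular, and we do not obtain infinitely many solutions for every metric. There we have the following bound, which comes from a more economical use of Dey's theorem.

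\begin{thm}\label{count}
Let $(M^{n+1},g)$ be closed, $n+1\ge3$. There is $\gamma>0$ such that, for every $c>0$, the number of closed $c$-CMC hypersurfaces with optimal regularity in the sense of \cite{De} is at least $\gamma c^{-1/n}$.
\end{thm}

Our hypersurfaces are \emph{doublings}: two nearby sheets joined by $N$ catenoidal necks. CMC doublings were built in flat tori by Ritor\'e \cite{Ri} and in the round sphere by Butscher--Pacard \cite{BP}. In more general manifolds they were built for small mean curvature by Pacard--Sun \cite{PS} and Mazurowski \cite{Ma}. Here $c$ is fixed and $N\to\infty$. We describe the sheets by a singular solution of a linear equation, following the linearized doubling method of Kapouleas and McGrath \cite{KM}. The necks then behave like repelling charges, an interpretation due to Chu and Stern \cite{CS} in the minimal case. Maximizing a reduced energy over very many positions is familiar from Lin--Ni--Wei \cite{LNW}.

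If the minimal hypersurface is degenerate, it has to move with the necks, and maximization must be replaced by min-max. We extend the reduced energy to all configurations of charges, including those which describe no hypersurface (Section \ref{s.red}). We then prove that a critical configuration whose Hessian has boundedly many positive eigenvalues is evenly spread (Section \ref{s.est}). This uses the idea of Earnshaw's theorem and the stress tensor, as used for vortices in \cite{SaS}. Section \ref{s.fam} provides a suitable minimal hypersurface for every metric, and Section \ref{s.pf} concludes.

\section{Notation and Preliminaries}

\subsection{Notation}
We assume that $M$ is connected. Hypersurfaces are smooth, closed and embedded unless we say otherwise.

\begin{tabular}{ll}
$|\Si|$, $P(\Omega)$ & the area of $\Si$, the perimeter of a Caccioppoli set $\Omega$\\
$\mathbf F$ & Pitts' metric on varifolds and on cycles\\
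$\tS$ & the double cover of $\Si$ formed by its unit normals\\
$J=-\Delta-V$ & the Jacobi operator, $V=|A_\Si|^2+\operatorname{Ric}(\nu,\nu)$\\
$B(p,r)$ & a geodesic ball in $\Si$\\
$\Phi(r)$ & the fundamental solution of $-\Delta$ in $\R^n$
\end{tabular}

\subsection{Two-sheeted graphs and the $\ac$ functional}
Even functions on $\tS$ are functions on $\Si$, and odd functions are normal vector fields. Put
\[\ip uv=\tfrac12\int_{\tS}uv,\qquad Q(u)=\tfrac12\int_{\tS}(|\nabla u|^2-Vu^2).\]
The mean curvature $H$ is the odd function for which $\ip H\phi$ is the first variation of area.

We parametrize the normal geodesics by the coordinate $t$ for which the volume form of $M$ is $d\mathrm{vol}_\Si\,dt$. The \emph{graph} of a small function $u$ on $\tS$ consists of the points with parameter $u(\nu)$ in the direction $\nu$. Its area minus $c$ times the signed volume between its two sheets is $\int_{\tS}\mathsf L(x,u,\nabla u)$, where $\mathsf L$ is smooth and
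\begin{equation}\label{lag}
\mathsf L(x,u,\xi)=\sqrt{1+|\xi|^2}+(H-c)u-\tfrac12Vu^2+O(|u|^3+|u||\xi|^2).
\end{equation}
We define $\mathsf L'$ by $\mathsf L=1+(H-c)u+\frac12(|\xi|^2-Vu^2)+\mathsf L'$. We also write $\ac(S)$ for the contribution of a piece $S$ lying over a part of $\Si$.

\subsection{Essential families}
\begin{defn}\label{ess}
An \emph{essential family} consists of a $k$-manifold $Y$ and, depending smoothly on $y\in Y$, a connected hypersurface $\Si_y$, a vector $a\in\R^k$ and a linear map $E$ from $\R^k$ to the smooth odd functions on $\tS_y$, such that:
\begin{itemize}
\item[(i)] $H=Ea$, and $J+EE^*$ is invertible on odd functions;
\item[(ii)] the map $\dot y\mapsto E^*\dot\phi+\dot a$ is an isomorphism $T_yY\to\R^k$, where $\dot\phi$ is the normal velocity of $\Si_y$;
\item[(iii)] the function $f(y)=|\Si_y|+\frac12|a|^2$ has a nonempty compact set of minimum points, or $Y$ is an interval and $f$ has a nonempty compact set of maximum points.
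\end{itemize}
\end{defn}
A nondegenerate minimal hypersurface is an essential family with $k=0$. The use of a finite rank penalty is borrowed from White \cite{Wh}.

\subsection{Two results from min-max theory}
A family of cycles has \emph{no concentration of mass} if its mass in balls of radius $r$ tends to $0$ with $r$, uniformly. Let $W_1>0$ be the infimum of the maximal mass over the noncontractible $\mathbf F$-continuous loops of mod $2$ boundaries. A loop is noncontractible when it lifts to a path from some $\Omega$ to $M\setminus\Omega$. Let $\mathcal W$ be the set of stationary integral varifolds of mass $W_1$ supported on minimal hypersurfaces.

\begin{thm}[Marques--Neves]\label{MN}
Let $3\le n+1\le7$.
\begin{itemize}
\item[(i)] \cite[Theorems 3.9, 3.10]{MN1} Along a noncontractible flat-continuous loop with no concentration of mass, the supremum of the mass is at least $W_1$.
\item[(ii)] \cite[Section 4]{MN2} For each $r>0$ there are $\eta>0$ and a noncontractible $\mathbf F$-continuous loop whose members of mass at least $W_1-\eta$ lie, as varifolds, within distance $r$ of $\mathcal W$.
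\end{itemize}
\end{thm}

\begin{thm}[see \cite{LS}]\label{LS}
Let $F$ be a smooth function with compact superlevel sets on a finite dimensional manifold, and let $\gamma_0$ be a map of the disc $D^j$ into it. Put $\mathbf L=\sup_\gamma\min F\circ\gamma$, over the maps homotopic to $\gamma_0$ relative to $\partial D^j$. If $\mathbf L<\min_{\partial D^j}F\circ\gamma_0$, then $F$ has a critical point at level $\mathbf L$ where the Hessian has at most $j$ positive eigenvalues.
\end{thm}

\section{Existence of an essential family}\label{s.fam}

\begin{pro}\label{exist}
If $3\le n+1\le7$, then $M$ contains an essential family.
\end{pro}

For a two-sided connected hypersurface, $\phi_1>0$ denotes the normalized first eigenfunction of $J$.

\begin{lem}\label{kur}
Let $\mathcal K$ be a nonempty set of connected minimal hypersurfaces of area $W$. Suppose that it is compact in the smooth topology and contains all nearby minimal hypersurfaces of area $W$. Suppose also that either
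\begin{itemize}
\item[(a)] every hypersurface near $\mathcal K$ has area at least $W$; or
\item[(b)] the members of $\mathcal K$ are two-sided and unstable, and every hypersurface near $\mathcal K$ with $\ip H{\phi_1}=0$ has area at least $W$.
\end{itemize}
Then there is an essential family.
\end{lem}
\begin{proof}
Let $\Pi$ be the identity in case (a) and the projection onto $\phi_1^\perp$ in case (b). On $\mathcal K$ we have $J\ge0$ on the range of $\Pi$. In case (b) this holds because $\ip H{\phi_1}=0$ defines a submanifold with tangent space $\phi_1^\perp$. By compactness there are vector fields $X_1,\dots,X_k$ on $M$ such that no nonzero Jacobi field of a member of $\mathcal K$ is orthogonal to all the normal parts $X_j^\perp$. Put $Ea=\sum a_j\Pi X_j^\perp$. Then $J+EE^*$ is invertible on $\mathcal K$.

By the implicit function theorem and elliptic regularity, the solutions $(\Si,a)$ of $H=Ea$ near $\mathcal K\times\{0\}$ form a $k$-manifold $Y$. On $\mathcal K\times\{0\}$ its tangent space is $\{J\dot\phi=E\dot a\}$, where $E^*\dot\phi+\dot a=0$ forces $(J+EE^*)\dot\phi=0$. So (i) and (ii) of Definition \ref{ess} hold after shrinking $Y$. Finally $f\ge W$, with equality exactly on $\mathcal K\times\{0\}$.
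\end{proof}

A \emph{path below $L$} is an $L^1$-continuous path of Caccioppoli sets with $\sup P<L$ and no concentration of mass. Part (i) below is a form of the interpolation lemma of Almgren and Pitts.

\begin{lem}\label{join}
(i) If $\Omega_j\to\Omega$ in $L^1$ and $\limsup P(\Omega_j)<L$, then for large $j$ a path below $L$ joins $\Omega_j$ to $\Omega$ and stays between their intersection and their union.

(ii) Let $\Omega^-\subset\Omega_0\subset\Omega^+$ and $P(\Omega_0)<L$. Among the sets reached from $\Omega_0$ by paths below $L$ staying between $\Omega^-$ and $\Omega^+$, there is one of least perimeter. It is locally perimeter minimizing in the interior of $\Omega^+\setminus\Omega^-$.
\end{lem}
\begin{proof}
(i) It suffices to treat a subsequence. Cover $M$ by finitely many balls $B_l$ so small that $P(\Omega;\bar B_l)$ and the areas of their concentric spheres are less than $\ve$. Choose the radii so that $\partial B_l$ carries no perimeter of our sets and $\mathcal H^n((\Omega_j\triangle\Omega)\cap\partial B_l)\to0$. For $l=1,2,\dots$, replace $\Omega_j$ by $\Omega$ on $U=B_1\cup\dots\cup B_{l-1}$ and on a ball growing to $B_l$. By lower semicontinuity on $U$, the perimeter is at most
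\[P(\Omega;U)+P(\Omega_j;M\setminus U)+2\ve+o(1)\le P(\Omega_j)+2\ve+o(1).\]
(ii) A minimizer exists by (i). A better competitor in a small ball could be inserted in the same way, by a path below $L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
Suppose that there is no essential family. Then every minimal hypersurface is degenerate. If $H_n(M;\mathbb Z_2)\ne0$, consider the homologically nontrivial cycles of least area. They are connected, and they satisfy Lemma \ref{kur}(a) by the regularity and compactness of minimizers. Hence $H_n(M;\mathbb Z_2)=0$, and every connected hypersurface separates $M$.

\textbf{Step 1: stable hypersurfaces} (compare \cite{So}). Consider the connected CMC hypersurfaces for which $J$ is positive on functions of mean zero and the solution of $J\phi=\mathrm{const}$, $\int\phi=1$, is positive. They include all connected stable minimal hypersurfaces. By the implicit function theorem they form a $1$-manifold. Each component is an interval $\{\Si_s\}$ foliating an open set, since the enclosed volume is monotone along it.

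If $|\Si_s|$ were not monotone, a subinterval with $Ea=\Lambda a$ and $a=H/\Lambda$ would be an essential family for large $\Lambda$. So we may take $|\Si_s|$ nondecreasing. The unit normal of the foliation then has $\dv\nu\ge0$. On a minimal leaf $dH/ds=0$, so that leaf has a positive Jacobi field and is stable. By the maximum principle,
\begin{equation}\label{trap}
\text{a connected minimal hypersurface contained in $\textstyle\bigcup_s\Si_s$ is a leaf.}
\end{equation}
Stable minimal hypersurfaces of bounded area form a compact set \cite{SS}. So each connected one lies in a compact maximal interval $[s_1,s_2]$ of minimal leaves, possibly a point. We call the union of these leaves its \emph{plateau}. We have $|\Si_s|<|\Si_{s_1}|$ for $s<s_1$. By the maximum principle, disjoint stable hypersurfaces have equal or disjoint plateaus.

\textbf{Step 2.} \emph{If $\Si'$ is near a connected unstable minimal hypersurface and $\ip H{\phi_1}=0$, then $|\Si'|\ge W_1$.}

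For a small fixed $s_0$, the area of the normal graph of $s\phi_1$ over $\Si'$ is concave for $|s|\le s_0$, and so is at most $|\Si'|$. The complement of these graphs consists of two strictly mean convex domains. By Theorem \ref{MN}(i) it suffices to join each such domain $D$ to $\emptyset$ below any $L>P(D)$.

Apply Lemma \ref{join}(ii) with $\Omega^-=\emptyset$ and $\Omega_0=\Omega^+=D$. Every minimizer $\Omega$ avoids a fixed collar of $\partial D$, since otherwise intersecting it with the inner parallel sets of $D$ lowers its perimeter. If $\Omega\neq\emptyset$, its boundary is therefore a stable minimal hypersurface. Slide the lowest component in one of its plateaus down to $s_1$. The sets so obtained are minimizers, so they never enter the collar. Sliding slightly further lowers the perimeter, which is impossible. Hence $\Omega=\emptyset$.

\textbf{Step 3.} \emph{Some member of $\mathcal W$ has an unstable component.}

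Suppose not. Let $\Omega_t$, $0\le t\le1$, be an $\mathbf F$-continuous path whose boundaries stay within $r$ of $\mathcal W$. We claim that for small $r$:
\begin{itemize}
\item $\Omega_1\ne M\setminus\Omega_0$;
\item if $P(\Omega_0),P(\Omega_1)<W_1$, then a path below $W_1$ joins $\Omega_0$ to $\Omega_1$.
\end{itemize}
Take counterexamples with $r\to0$. A subsequence of the paths converges, in the Hausdorff sense, to a connected set of pairs $(\Omega,\mathsf V)$ with $\mathsf V\in\mathcal W$ and $\partial\Omega\subset\operatorname{spt}\mathsf V$. By connectedness, the plateaus of the components of $\mathsf V$ are the same for all these pairs, and so is the part of $\Omega$ outside them. This proves the first assertion.

For the second, enlarge these plateaus to disjoint slabs $\{s^-\le s\le s^+\}$. The sets $\Omega_0$ and $\Omega_1$ have perimeter $o(1)$ near $\Si_{s^+}$. Apply Lemma \ref{join}(ii) to each of them, allowing changes only in a thin collar of $\Si_{s^+}$. By the monotonicity formula the new set has no boundary near $\Si_{s^+}$. Say it is empty there; otherwise argue with its complement. Remove from it the region between $\Si_s$ and $\Si_{s^+}$, with $s$ decreasing from $s^+$ to $s^-$. Since $\dv\nu\ge0$, the divergence theorem shows that the perimeter never exceeds its initial value. After this is done in all slabs, the two sets have the same $L^1$ limit, and their perimeters are at most $\sum|\Si_{s^-}|+o(1)$, where $\sum|\Si_{s^-}|<W_1$. Lemma \ref{join}(i) proves the claim.

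Now take the loop of Theorem \ref{MN}(ii). By the first assertion its mass is less than $W_1-\eta$ somewhere. Finitely many arcs of $\{\text{mass}>W_1-\eta\}$ reach $W_1-\eta/2$. Replacing them by paths below $W_1$ contradicts Theorem \ref{MN}(i).

\textbf{Step 4.} By Steps 2 and 3, the set $\mathcal K$ of connected unstable minimal hypersurfaces of area $W_1$ is nonempty. By Step 2 its members have $J\ge0$ on $\phi_1^\perp$, so they have index one. By Sharp's compactness theorem \cite{Sh}, a sequence in $\mathcal K$ subconverges in the Hausdorff sense to a connected minimal hypersurface. The convergence is smooth and of multiplicity one unless the limit is stable, and \eqref{trap} excludes a stable limit. So $\mathcal K$ is compact, and Lemma \ref{kur}(b) gives an essential family after all.
\end{proof}

\section{Reduction to a system of charges}\label{s.red}

\subsection{Scales and Green's functions}
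From now on $n\ge2$ is arbitrary. Fix $c>0$ and an essential family. Replace $Y$ by a component, meeting the extremal set of $f$, of a relatively compact neighbourhood of that set. We write $\Si$ for $\Si_y$.

By compactness, restrictions of finitely many functions on $M$ define maps $E':\R^{k'}\to C^\infty(\Si)$, $k'\ge1$, for which $J+E'E'^*$ is uniformly positive on even functions. The operator
\[\mathcal L=J+EE^*+E'E'^*\]
is invertible and preserves parity. Let $G$ be its Green's function on $\Si$, that is, on even functions. With $r=\dist(x,x')$, the usual parametrix gives
\begin{equation}\label{green}
|\nabla^j(G(x,x')-\Phi(r))|\le C_jr^{3-n-j}\qquad(j\ge1).
\end{equation}

We use a large constant $A$ and a parameter $d\to0$, the distance between necks. Let $N$ be the size of a maximal $d$-separated subset of one fixed $\Si_y$, so that $N$ is comparable to $d^{-n}$. Put
\[K=d^{-1/(n-1)},\qquad\tau_0=d/K=K^{-n},\qquad h=K^{1/3}\tau_0,\qquad\rho=d/A.\]
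Then $\tau_0^{n-1}=d^n$ and $d^2\le\tau_0\ll h\ll d$.

\emph{Constants $C$ are independent of $A$ and $d$. The symbols $O$ and $o$ refer to $d\to0$ and may depend on $A$.} We write $x\preceq x'$ if $x=O(K^\ve x')$ for all $\ve>0$. H\"older norms on $\Si$ are scaled to the length $d$.

Let $\mathcal C=\{(X,\pm\kappa(|X|))\}\subset\R^{n+1}$ be the catenoid, with $\kappa(1)=0$ and $\kappa'(r)=(r^{2n-2}-1)^{-1/2}$. The catenoid $\tau\mathcal C$ has flux $q=|S^{n-1}|\tau^{n-1}$, which defines $\tau=\tau(q)$. We always assume $A^{-1}<q/d^n<A$. Put $R=\rho/\tau$ and $w_*=\tau(d^n)\kappa(K)$. Then
\begin{equation}\label{height}
\tau\kappa(R)=w_*(q/d^n)^{\frac1{n-1}}+O(d^2),\qquad \tau_0\le Cw_*\preceq\tau_0,\qquad d^2\le Cw_*/\log K.
\end{equation}

Let $\Gamma_p$ be the Dirichlet Green's function of $J$ on $B(p,\rho)$ with pole $p$, extended by zero. Then $J\Gamma_p=\delta_p-m_p$, where $m_p$ is $1+O(d^2)$ times the uniform probability measure on $\partial B(p,\rho)$. On $\tS$ we let $m_p$ act on even parts.

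\subsection{One neck}
Fix $B=B(p,\rho)$ with normal coordinates $x$. Over $B$ a graph consists of the sheets $t=\pm u^\pm(x)$. For boundary values $U=(U^+,U^-)$ put
\[\mathcal D(q,U)=q\,m_p(U)+\min\big\{|B|+\ip{H-c}{\hat u}+\tfrac12Q(\hat u):\ \hat u=U\text{ on }\partial B\big\},\]
with integrals over the two lifts of $B$. We locate a neck $S$ by
\[\mathbf c(S)=\int_Sx\,\eta(\nu_t)\,d\mathcal H^n,\]
computed in the Euclidean metric of the coordinates $(x,t)$. Here $\nu_t$ is the vertical component of the normal. The even bump function $\eta\geq0$ is so narrow that on $\mathcal C$ the integrand is supported in $|X|<3/2$.

Write $r=|X|$ and $\mathcal C_R=\mathcal C\cap\{r\le R\}$. We take graphs over $\mathcal C$ along a transversal field which shares its symmetries and equals $\pm\partial_t$ for $r\ge2$. Let $\mathcal J$ be the second variation operator of area for such graphs, relative to an invariant measure equal to $dX$ on the ends. Let $\int\psi Z$ be the first variation of $\mathbf c$. The components of $Z$ are compactly supported first spherical harmonics, and they pair nondegenerately with the horizontal translations. With H\"older norms scaled to the length $r$, put
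\[\|\psi\|=\sup|\psi|+\|r^{n-1}\nabla\psi\|_{1,\alpha},\qquad\|\varphi\|'=\|r^n\varphi\|_{0,\alpha}.\]
The next lemma is of a standard type; compare \cite{MP}.

\begin{lem}\label{lin}
Let $\psi$ range over functions equal to one constant $\psi(R)$ on all of $\partial\mathcal C_R$, and $\lambda$ over $\R^n$. For large $R$ the map
\[(\psi,\lambda)\mapsto\Big(\mathcal J\psi-\lambda\cdot Z,\ \int\psi Z,\ \int_{\partial\mathcal C_R}\partial_r\psi\Big)\]
has an inverse of norm $O(\log^2R)$.
\end{lem}
\begin{proof}
Let the data have norm at most $1$. On the ends, $\mathcal J=-\dv((I+O(r^{2-2n}))\nabla\,\cdot)$. For the spherical mean we solve an ODE with zero Cauchy data at the waist, and get $|\psi'|\le Cr^{1-n}\log R$. We then fix the flux with the dilation field, which is even and has nonzero flux. We equalize the boundary values with the vertical translation, which is $\pm1$ on the ends.

The part with zero spherical means solves a Dirichlet problem of Fredholm index zero. By Schauder estimates it suffices to bound $\sup r^{n-2}|\psi|+|\lambda|$ uniformly in $R$. The $L^2$ norm of $\psi(r,\cdot)$ on $S^{n-1}$ is a subsolution of the ODE for first harmonics. For large $r$ that ODE operator maps $r^{2-n}$ to $(n-1+o(1))r^{-n}$. So $r^{n-2}|\psi|$ is controlled by the data and by $\psi$ on a fixed compact set.

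If the bound failed, a limit would give a nonzero solution of $\mathcal J\psi=\lambda\cdot Z$, $\int\psi Z=0$ on $\mathcal C$, with $\psi=O(r^{2-n})$. Pairing with horizontal translations gives $\lambda=0$. The harmonic of degree $l\ge1$ of $\psi$ then decays like $r^{2-n-l}$. Comparison with the positive profile of the translations shows that $\psi$ is a translation. Hence $\psi=0$, a contradiction.
\end{proof}

\begin{pro}\label{neck}
Suppose $|U|_*:=h^{-1}\sup|U^+-U^-|+d^{-1}\|\nabla U\|_{1,\alpha}=O(1)$. There are a number $\sigma$ and an embedded cylinder $S$ bounded by the graph of $U+\sigma$, depending smoothly on $(y,p,q,U)$, such that $(S,\sigma)$ is a critical point of
\[\tfrac12\ac(S)-\mathcal D(q,U+\sigma)\qquad\text{subject to }\mathbf c(S)=0.\]
The even part of $U+\sigma$ is $\tau\kappa(R)+O(d^2)$. The critical value $\mathcal N$ is unchanged when a constant is added to $U$, and its $U$-gradient is a density $\mathsf g$ on the two boundary spheres. We have
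\begin{equation}\label{neckest}
\mathcal N-e_0(q)\preceq h\tau_0d^n,\qquad\|\mathsf g\|_{1,\alpha}\preceq d^2,
\end{equation}
for a function $e_0=O(d^nw_*)$ with $e_0'=-\tau\kappa(R)+O(d^2)$. The bounds \eqref{neckest} also hold for all derivatives in $p/d$, $q/d^n$ and $U$, the last measured by $|\cdot|_*$.
\end{pro}
\begin{proof}
\textbf{Step 1: existence.} Let $u_0$ solve the Euclidean problem $-\Delta u_0=c-H$ on the two discs, with boundary values $U$. Put $z=\frac12(u_0^+(0)-u_0^-(0))=O(h)$, and use the coordinates $(x,t-z)/\tau$. On the ends let $\phi_0=(u_0(\tau X)-u_0(0))/\tau$, cut off in $2\le r\le3$ so as to vanish for $r\le2$. Then $\|\nabla\phi_0\|_{1,\alpha}=O(d)$.

We seek $S$ as the graph of $\phi=\phi_0+\psi$, with $\psi$ as in Lemma \ref{lin}. On the ends this means $u^\pm=\pm z+\tau(\kappa+\phi)$. The boundary values are $U+\sigma$, with
\[\sigma=\tau\kappa(R)+\tau\psi(R)-\tfrac12(u_0^+(0)+u_0^-(0)).\]
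For $\|\psi\|\le1$ we have $u=O(h)$ and $\nabla u=O(r^{1-n})$, and also $\tau=O(r^{-n})$. By \eqref{lag}, the rescaled Euler--Lagrange operator of $\ac$ is therefore the Euclidean one for area, plus $\tau(H-c)$ on the ends, plus an error $O(h)$ in $\|\cdot\|'$. The term $\tau(H-c)$ cancels $-\Delta\phi_0$ for $r\ge3$.

Let $\hat u$ be the minimizer defining $\mathcal D(q,U+\sigma)$. It differs from $u_0+\sigma$ by $O(hd^2)$, with gradient $O(hd)$. The boundary term of the first variation is
\begin{equation}\label{mis}
\mathsf g=\mathsf L_\xi\cdot\nu-\partial_\nu(\hat u-q\Gamma_p)=\partial_r\psi+O(hd),
\end{equation}
and criticality in $\sigma$ means $\int\mathsf g=0$. So, with a multiplier $\lambda$ for the constraint, we must equate the map of Lemma \ref{lin} to a remainder. This remainder is $O(d)$ at $(\psi,\lambda)=0$ and has derivative $O(d+\|\psi\|+|\lambda|)$. The contraction principle gives a unique small solution, with $\|\psi\|\preceq d$. The cylinder is embedded, because $|\phi|=o(\kappa)$ for $r\geq2$. The bound for $\mathsf g$ follows from \eqref{mis}.

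\textbf{Step 2: the energy.} We write $\approx$ for equality up to an error $\preceq h\tau^n$. Unmarked integrals are over the two ends $2\le r\le R$, and $B_R$ is the Euclidean ball. Before rescaling, the integral of $|\nabla u|^2$ over the ends is $\preceq\tau^n$, and that of $|u-\hat u|$ is $O(d^{n+2})$. Subtracting the integrands of $\ac(S)$ and $2\mathcal D$ and using \eqref{lag}, we find
\begin{multline*}
2\mathcal N+2q\,m_p(U+\sigma)\approx\tau^n\Big[\mathrm{Area}(\phi)-2|B_R|-\tfrac12\int|\nabla\phi_0|^2\\
+\tau\int(H-c)\big(\kappa-\kappa(R)+\psi-\psi(R)\big)\Big],
\end{multline*}
where $\mathrm{Area}(\phi)$ is Euclidean. Since $\mathcal C$ is minimal, $\|\psi\|\preceq d$ and $d^2\le h$, Taylor's formula gives
\[\tau^n\mathrm{Area}(\phi)\approx\tau^n\Big[|\mathcal C_R|+R^{1-n}\int_{\partial\mathcal C_R}\phi+\tfrac12\int|\nabla\phi_0|^2+\int\nabla\phi_0\cdot\nabla\psi\Big].\]
Also $2q\,m_p(U+\sigma)\approx2q\tau\kappa(R)+\tau^nR^{1-n}\int_{\partial\mathcal C_R}\phi$. The remaining terms with $\psi$ cancel on integrating by parts. The remaining term with $H$ vanishes because $H$ is odd. Hence $\mathcal N\approx e_0(q)$, where
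\[e_0=\tau^n\big(\tfrac12|\mathcal C_R|-|B_R|\big)-q\tau\kappa(R)+c\tau^{n+1}\int_{B_R\setminus B_2}(\kappa(R)-\kappa)\,dX.\]
By the first variation formula, the first term has differential $q\,\mathrm d(\tau\kappa(R))$. The last term has $q$-derivative $O(d^2)$. This gives $e_0'$.

\textbf{Step 3: derivatives.} Identify the domains for nearby $q$ by radial maps which fix $X$ for $r\le3$ and fix $x$ for $|x|\ge\rho/2$. The equations of Step 1 then have bounded derivatives of every order in $\psi$, $\lambda$ and the normalized parameters. By Lemma \ref{lin}, all derivatives of $\psi$, $\mathcal N-e_0$ and $\mathsf g$ are $\preceq1$. The bounds \eqref{neckest} are fixed powers of $K$ and hold on a larger parameter set. Interpolating them with derivatives of high order loses an arbitrarily small power of $K$.
\end{proof}

\subsection{The energy of a configuration}
A \emph{configuration} is a tuple $\theta=(y,b,p,q)$. Here $b\in\R^{k'}$, $|b|<1$, the points $p_1,\dots,p_N\in\Si_y$ are distinct, and $A^{-1}<q_i/d^n<A$. Put
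\[\mu=\sum q_i\delta_{p_i},\quad c_b=c+E'b,\quad w=G(c_b-\mu),\quad w_i=w+q_iG(\cdot,p_i),\quad\hat f=f+\tfrac12|b|^2.\]
The function $w$ models half the distance between the sheets. The model energy is
\[F_0=\hat f-\tfrac12\ip{c_b}{Gc_b}+\sum_iq_iGc_b(p_i)-\tfrac12\sum_{i\ne j}q_iq_jG(p_i,p_j)-\sum_ie(p_i,q_i),\]
where $e(p,q)=\frac12q^2\big(G(\cdot,p)-\Gamma_p\big)(p)+cq\int\Gamma_p-e_0(q)$. The difference $G(\cdot,p)-\Gamma_p$ solves an equation with smooth right side in $B(p,\rho)$, and \eqref{green} describes its boundary values. With \eqref{height} this gives $e=O(d^nw_*)$ and
\begin{equation}\label{self}
\partial_qe=q\Phi(\rho)+w_*(q/d^n)^{\frac1{n-1}}+O(d^2),\qquad\nabla_p^je=O(d^{n+3-j})\quad(j=1,2).
\end{equation}

We now add the nonlinear terms, switched off wherever the configuration is irregular. Let $\chi$ be a cutoff equal to $1$ on $(-\infty,\frac54]$ and to $0$ on $[\frac32,\infty)$. Define $\bar w$ like $w$, but with each $G(\cdot,p_i)$ replaced by
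\[(1-\chi(3r/\rho))\,G(\cdot,p_i)+\chi(3r/\rho)\,\Phi(\rho),\qquad r=\dist(\cdot,p_i).\]
It is smooth, and it equals $w$ outside the balls $B(p_i,\rho/2)$. Embed $M$ isometrically in a Euclidean space and put
\begin{align*}
\mathsf n(x)&=\sum_i\Big(1+\frac{|x-p_i|^2}{(100n\rho)^2}\Big)^{-\frac{n+1}2},\\
\zeta&=\chi(\mathsf n)\,\chi\Big(A^{-2n-1}\big(d^{-2}\bar w^2+d^{-2}|\nabla\bar w|^2+|\nabla^2\bar w|^2\big)\Big).
\end{align*}
For $j\ge3$ we have $\nabla^j\bar w=O(1+d^{2-j}\mathsf n)$. So if $x\in\operatorname{spt}\zeta$, then $\nabla^j\bar w=O(d^{2-j})$ on $B(x,10\rho)$ for all $j\ge1$, and this ball contains at most one $p_i$.

Write $B_i=B(p_i,\rho)$. For a function $v$ on $\tS$ put $u=w+v$ and $U_i=u|_{\partial B_i}$, and define
\begin{align*}
\mathcal R(\theta,v)&=\tfrac12\int_{\tS\setminus\bigcup B_i}\zeta\,\chi(\bar w^2/h^2)\,\mathsf L'(x,u,\nabla u)+\sum_i\zeta(p_i)\big(\mathcal N(p_i,q_i,U_i)-e_0(q_i)\big),\\
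\mathcal F(\theta,v)&=F_0(\theta)+\tfrac12\ip v{\mathcal Lv}+\mathcal R(\theta,v).
\end{align*}
Call $p_i$ \emph{isolated} if no other point is within $7\rho$ of it. Only the balls around isolated points meet $\operatorname{spt}\zeta$. We take $v$ continuous, and $C^{2,\alpha}$ on both sides of the boundaries of these balls, with the norm $\|v\|=\sup|v|+\|\nabla v\|_{1,\alpha}$.

\begin{pro}\label{red}
For small $d$ and every configuration $\theta$, the function $\mathcal F(\theta,\cdot)$ has a unique critical point with $\|v\|\le h$. The critical value is $F_0+F_1$, where $F_1$ is smooth and, uniformly,
\[F_1=o(1),\quad\partial_{q_i}F_1=o(w_*),\quad\nabla_{p_i}F_1=o(d^nw_*),\quad\nabla_{p_i}\nabla_{p_j}F_1=o(d^n).\]
\end{pro}
\begin{proof}
The first integrand of $\mathcal R$ is supported where $u=O(h)$ and $\nabla u=O(d)$. There $\mathsf L'=O(hd^2)$, and each derivative in $u$ or $\xi$ costs a factor $h^{-1}$ or $d^{-1}$ respectively. Split this integral by a partition of unity at scale $d$. Then $\nabla_v\mathcal R$ is a sum of sources supported in balls of radius $O(d)$ with bounded overlap. By \eqref{neckest}, each source has volume density $\preceq\tau_0/d$ in $C^{0,\alpha}$, surface density $\preceq\tau_0$ in $C^{1,\alpha}$, and integral $\preceq\tau_0d^n$ on each sheet.

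Apply $\mathcal L^{-1}$ to one source. At distance $r$ the result and its gradient are
\[\preceq\tau_0d^n(d+r)^{-n}.\]
Near the source this follows from the Schauder estimates for volume and single layer potentials. Elsewhere it follows from the bounds on the Green's function. Summing loses a factor $\log K$, so $\|\mathcal L^{-1}\nabla_v\mathcal R\|\preceq\tau_0=K^{-1/3}h$. The same bound holds for the derivative in any direction of norm $h$. Hence $v\mapsto-\mathcal L^{-1}\nabla_v\mathcal R$ is a contraction of the ball $\|v\|\le h$.

To differentiate at a given $\theta$, pull everything back by diffeomorphisms which preserve normal coordinates on the balls $B(p_i,2\rho)$ around its isolated points. When only $p_i$ moves, we take them supported in $B(p_i,3\rho)$. The function space is then fixed, so $v$ and $F_1$ are smooth.

Let $\partial=d\nabla_{p_i}$ and $r=\dist(\cdot,p_i)$. Then, together with their scaled derivatives,
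\[\partial\bar w=O\big(d^{n+1}(d+r)^{1-n}\big),\qquad|\nabla\partial\bar w|+d|\partial\mathsf n|=O\big(d^{n+1}(d+r)^{-n}\big).\]
Applying $\partial$ multiplies the bound $O(hd^2)$ for the first integrand by $h^{-1}$ times the first of these bounds plus $d^{-1}$ times the second. The pullback adds a factor $O(1)$ near $p_i$. The neck terms have density $\preceq h\tau_0$ and behave in the same way, with $d^{-1}$ in place of $h^{-1}$, because $\partial\bar w$ is even. Integrating,
\begin{equation}\label{dR}
\partial\mathcal R=O(d^{n+3}+K^\ve h\tau_0d^n)=o(d^{n+1}w_*).
\end{equation}
The factors above are bounded, and second derivatives of $\bar w$ and $\mathsf n$ obey the same estimates. So \eqref{dR} survives a second derivative, either $d\nabla_{p_j}$ or one in a direction $\dot v$ of norm $h$. The corresponding derivatives of the pulled back form $\ip v{\mathcal Lv}$ are $O(d^nh^2)=o(d^{n+1}w_*)$. Differentiating the fixed point equation gives $\|\partial v\|=O(h)$. This proves both estimates in $p$.

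For $\partial=d^n\partial_{q_i}$, both $\partial\bar w$ and $\nabla\partial\bar w$ are $O(d^n(d+r)^{1-n})$. The same count gives $\partial\mathcal R=O(d^{n+2}+K^\ve h\tau_0d^{n-1})=o(d^nw_*)$.
\end{proof}

\subsection{From critical configurations to hypersurfaces}
We call $\theta$ \emph{$C_1$-uniform} if the points $p_i$ are $d/C_1$-separated and $C_1d$-dense, and
\[C_1^{-1}\le q_i/d^n\le C_1,\qquad|\bar w|\le C_1w_*,\qquad|\nabla w|\le C_1d^n\dist(\cdot,\{p_i\})^{1-n}.\]

\begin{pro}\label{exact}
Let $A$ be large in terms of $C_1$, let $d$ be small, and let $\theta$ be $C_1$-uniform. If $F_0+F_1$ is critical in $b$ at $\theta$, then $b=o(1)$. If it is critical in all variables, then $a=o(1)$. In that case the graph $S_0$ of $u$ outside $\bigcup B_i$ and the necks $S_i$ form a smooth, connected, embedded hypersurface $S$. It bounds a domain within distance $O(h)$ of $\Si_y$, and has mean curvature $c$ with respect to the inward normal.
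\end{pro}
\begin{proof}
Uniformity and elliptic estimates give $|\nabla\bar w|\le CA^{n-1}d$, $|\nabla^2\bar w|\le CA^n$ and $\mathsf n\le1+C/A$. So all the cutoffs in $\mathcal R$ equal $1$ near $\theta$. Put $\hat u=u+\sum q_i\Gamma_{p_i}$ and $\mathcal P=\frac12|E^*u-a|^2+\frac12|E'^*u-b|^2$. Then
\[F_0+\tfrac12\ip v{\mathcal Lv}=|\Si|+\ip{H-c}{\hat u}+\tfrac12Q(\hat u)+\sum_i\big(q_im_{p_i}(u)+e_0(q_i)\big)+\mathcal P.\]
Indeed, the right side is quadratic in $v$ with Hessian $\mathcal L$. It is critical at $v=0$, because $H=Ea$ and $\mathcal Lw=c_b-\mu$. Its value there is $F_0$, by Green's formula and the definition of $e$.

On $B_i$ let $k_i$ be the difference between $\hat u$ and the minimizer defining $\mathcal D(q_i,U_i)$. Adding $\mathcal R$ to the identity above gives
\begin{equation}\label{true}
\mathcal F=\tfrac12\ac(S_0)+\mathcal P+\sum_i\Big[\tfrac12\ac(S_i)+\tfrac12Q(k_i)+\mathcal D(q_i,U_i)-\mathcal D(q_i,U_i+\sigma_i)\Big].
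\end{equation}
This expression is stationary in $\hat u$, and in $(S_i,\sigma_i)$ subject to the constraints. So we may move these as we like when we vary $\theta$.

Varying $b$ gives $b=E'^*u=o(1)$. Varying $q_i$ then gives $\sigma_i=0$, so the pieces fit together continuously. Put $\alpha=a-E^*u$. Varying $k_i$ gives $Jk_i=E\alpha$, so $k_i=O(d^2|\alpha|)$. Next vary $u$ outside the balls, and the necks near their boundaries. This gives
\begin{equation}\label{fv}
\tfrac12\delta\ac=\ip{E\alpha}{\dot u},
\end{equation}
where $\dot u$ is extended into the $B_i$ by $J\dot u=0$. In particular the corners of $S$ along the $\partial B_i$ have angle $O(d|\alpha|)$. Inside $S_i$ the first variation is $\lambda_i\cdot\delta\mathbf c_i$ for some $\lambda_i\in\R^n$.

Now move $y$ with unit speed and the $p_i$ with bounded speeds. Transport $S$ and the $k_i$ by the diffeomorphisms used in Proposition \ref{red}, keeping $t$ fixed. This preserves the constraints. Near the $i$-th waist, the velocity of $S$ in $M$ is a constant vector up to $O(h)$ and has bounded gradient. So we can choose $\dot p_i$ to make $\delta\mathbf c_i$ vanish on this velocity. On $S_0$ the velocity is bounded and its vertical part is $\dot\phi+O(d)$. The slopes there are $O(d)$, and the corners have total measure $O(d^{-1})$. So \eqref{fv} gives $\frac12\delta\ac=\alpha\cdot E^*\dot\phi+o(|\alpha|)$. Since $\hat u=O(h)$, the derivative of $E^*u$ is $O(h/d)$. The derivative of $\sum Q(k_i)$ is $o(|\alpha|)$. Hence \eqref{true} yields
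\[0=\alpha\cdot(E^*\dot\phi+\dot a)+o(|\alpha|).\]
By Definition \ref{ess}(ii), $\alpha=0$. Thus $a=E^*u=o(1)$ and there are no corners. Moving one $p_i$ alone now gives $\lambda_i=0$. So $S$ is critical for $\ac$, and it is smooth by elliptic regularity.

The even part of $\bar w+v$ is $O(d)$-Lipschitz. On each $\partial B_i$ it is at least $w_*/C$, because $\sigma_i=0$. These spheres are $O(d)$-dense and $d^2=o(w_*)$, so it is positive everywhere. Hence the two sheets of $S_0$ are disjoint, and $S$ is embedded.
\end{proof}

\section{Estimates for critical configurations}\label{s.est}

Let $\beta$ be a smooth convex function on $(1/A,A)$ which vanishes on $[2/A,A/2]$ and tends to $+\infty$ at both ends. Put
\[F=F_0+F_1-d^nw_*\sum_i\beta(q_i/d^n).\]

\begin{pro}\label{apriori}
There are $\delta>0$ and $C_1$, independent of $A$, with the following property for large $A$ and small $d$. Suppose that $F$ is critical in $(p,q)$ at $\theta$, that its Hessian in $p$ has at most $k+k'$ positive eigenvalues, and that $\|w\|_{L^1}+|b|\le\delta$. Then $\theta$ is $C_1$-uniform and $F(\theta)=\hat f(y,b)+o(1)$.
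\end{pro}

We assume these hypotheses throughout the section. We have
\begin{equation}\label{weq}
\Delta w=\mu-c'-Vw,\qquad c'=c_b-E'E'^*w,\qquad\|c'-c\|_{C^1}\le C\delta.
\end{equation}
Let $\mathsf s(t)=t^{1/(n-1)}+\beta'(t)$. This is an increasing bijection $(1/A,A)\to\R$ with Lipschitz inverse. By \eqref{self} and Proposition \ref{red},
\begin{equation}\label{crit}
\nabla w_i(p_i)=o(w_*),\qquad w_i(p_i)-q_i\Phi(\rho)=w_*\big(\mathsf s(q_i/d^n)+o(1)\big).
\end{equation}
Up to $o(d^n)$, the diagonal and off-diagonal blocks of the Hessian are
\begin{equation}\label{hess}
q_i\nabla^2w_i(p_i)\qquad\text{and}\qquad-q_iq_j\nabla_{p_i}\nabla_{p_j}G(p_i,p_j).
\end{equation}

Given disjoint balls $D_i=B(p_i,r_i)$, let $\Si'$ be their complement. Put $\tilde c=-\Delta w$ on $\Si'$ and $\tilde c=-\Delta w_i$ on $D_i$.

\begin{lem}\label{stress}
Let $X$ be a vector field. Suppose that $|\tilde c|\le C$ and $|\nabla w_i|+r_i+q_ir_i^{1-n}\le L_i$ on each $D_i$ meeting its support. Then
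\[\Big|\int_\Si\tilde c\,X\cdot\nabla w\Big|\le C\int_{\Si'}|\nabla w|^2|\nabla X|+C\sum_iL_i^2r_i^n\sup_{D_i}(|X|+|\nabla X|)+o(w_*)\int|X|\,d\mu.\]
\end{lem}
\begin{proof}
The tensor $T=dw\otimes dw-\frac12|\nabla w|^2g$ has divergence $\Delta w\,dw$. Integrate by parts on $\Si'$. On $\partial D_i$, replace $X$ by its value at $p_i$ in normal coordinates, and replace $w$ by $w_i-q_i\Phi$ using \eqref{green}. The part of $T$ which is quadratic in $\Phi$ integrates to zero by symmetry. The divergence theorem on $D_i$ applies to the other two parts. We obtain
\[\int_{\partial D_i}T(X,\nu)=q_iX\cdot\nabla w_i(p_i)-\int_{D_i}\tilde c\,X\cdot\nabla w,\]
with an error at most $CL_i^2r_i^n\sup_{D_i}(|X|+|\nabla X|)$ from the replacements and from curvature. Now use \eqref{crit}.
\end{proof}

\begin{lem}\label{sep}
Let $\ell:\Si\to[d/A,Ad]$ be continuous, with $\Theta^{-1}\le q_i/\ell(p_i)^n\le\Theta$. Suppose that $\ell(x)/\ell(x')\to1$ whenever $\dist(x,x')=O(d)$. Put
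\[\lambda=\min\big\{1,\ \min_{i\ne j}\dist(p_i,p_j)/\ell(p_i)\big\},\qquad r_i=\lambda\ell(p_i)/5.\]
If $\delta$ is small, then $\lambda\ge1/C_\Theta$, $|\nabla w|\le C_\Theta\ell$ on $\Si'$, and $|\nabla w_i|\le C_\Theta\ell$ on $D_i$. Here $\delta$ is independent of $A$ and $\Theta$, and $C_\Theta$ depends on $\Theta$ but not otherwise on $A$.
\end{lem}
\begin{proof}
We run the argument first for $\ell=d$ and $\Theta=A$. We then run it for general $\ell$, knowing from the first run that $\nabla w=O(d)$ on $\Si'$.

Let $x$ maximize $|\nabla w|/\ell$ on $\Si'$. Put $L=|\nabla w(x)|$, $r=\lambda\ell(x)$ and $L_0=\Theta\lambda^{1-n}\ell(x)\ge r$. In both runs, $|\nabla w|\le(1+o(1))L$ on the part of $\Si'$ lying in the balls used in Steps 1 and 2. Also $|w|\le C(L+\delta)$ on $\Si'$. By \eqref{weq}, and the maximum principle for $w_i$ and $|\nabla w_i|$ on $D_i$, we have in these balls
\begin{equation}\label{rough}
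|\nabla w_i|\le C(L+L_0)\text{ on }D_i,\qquad|\tilde c-c|+|\nabla\tilde c|\le C(L+L_0+\delta)\text{ piecewise}.
\end{equation}
In Steps 1 and 2 we show that $L\le\Lambda L_0$ for a large constant $\Lambda$. Suppose not.

\textbf{Step 1: the field is weak near the charges.} Fix $i$ and a large $m$. Add to $w$ the terms $q_jG(\cdot,p_j)$ with $p_j\in B(p_i,2mr)$. On $B(p_i,mr)$, the resulting function has gradient at most $CL+C_mL_0$ and Laplacian at most $C_m(1+L)$. By \eqref{crit}, its gradient at $p_i$ is at most $C_mL_0$. Interior estimates give
\[|\nabla w|\le CL/m+C_m(L_0+r+rL)\le L/4\quad\text{on }\partial D_i,\]
if we choose first $m$ and then $\Lambda$ large.

\textbf{Step 2: a strong field is impossible.} Extend $\nabla w(x)/L$ to a unit field $e$ by radial parallel transport. Put $\psi=(|\nabla w+Le|-\frac32L)_+$ on $\Si'$ and $\psi=0$ on the $D_i$. By Step 1 and the Bochner and Kato inequalities, $\Delta\psi\ge-C(L+\delta)$ weakly. Moreover $\psi\le(\frac12+o(1))L$ and $\psi(x)=L/2$.

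Suppose $t\ge L_0\Lambda$, or $t$ is fixed, and $t^2(1+\delta/L)$ is less than a small constant. The mean value inequality shows that $\psi/L$ is close to $\frac12$ on most of $B(x,t)$, and there $\nabla w/L$ is close to $e$. Also $\int_{D_i}|\nabla w|\le CL|D_i|$. So for a standard bump function $\varphi$ on $B(x,t/2)$,
\begin{equation}\label{aligned}
\int\varphi\,e\cdot\nabla w\ge Lt^n/C,\qquad\int\varphi|\nabla w|\le CLt^n.
\end{equation}
If $L\ge\delta$, take $t$ to be a small constant and integrate by parts to get $L\le C\|w\|_{L^1}$. So $L\le C\delta$ in any case, and $|\tilde c-c|\le C\delta$.

Now take $t=C_2L$, which is allowed if $\delta$ is small in terms of $C_2$. By \eqref{weq}, $\int\varphi\,d\mu\le Ct^n$. Lemma \ref{stress} with $X=\varphi e$ and \eqref{aligned} give
\[Lt^n\le CL^2t^{n-1}+o(w_*)t^n.\]
This is false for large $C_2$. Hence $|\nabla w|\le C\Theta\lambda^{1-n}\ell$ on $\Si'$.

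\textbf{Step 3: separation.} Suppose that $\lambda\to0$ along a sequence with $\Theta$ fixed. We allow $A$ to vary, with $d$ so small that all $o(1)$ terms tend to zero. Rescale around a pair realizing $\lambda$ so that its distance becomes $1$, and divide the charges by $\ell^n$. By Step 2 and \eqref{rough}, a subsequence converges to a separated set of at least two points $p_i\in\R^n$, with charges in $[\Theta^{-1},\Theta]$, and a function $w$ with
\[\Delta w=\sum q_i\delta_{p_i},\qquad\nabla w_i(p_i)=0.\]
Its gradient is bounded away from the points. The limit of \eqref{hess} has at most $k+k'$ positive directions among finitely supported vectors. Its diagonal blocks are trace free, and its other blocks are $q_iq_j\nabla^2\Phi(p_i-p_j)$.

Take two points and an orthonormal eigenbasis $e_l$ of their block. Move them by $e_l$ and $\pm e_l$, with the sign making the cross term positive. On summing over $l$ the diagonal terms disappear. So one of these motions has second variation at least $|p_i-p_j|^{-n}/C_\Theta$.

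Order the points by norm. Suppose that $|p_{j+1}|/|p_j|$ is bounded along an infinite subsequence. Choose such consecutive pairs at rapidly increasing radii $R_l$. The $l$-th pair has a motion with second variation at least a fixed multiple of $R_l^{-n}$. For $l<l'$ the cross term is $O(R_{l'}^{-n})=o((R_lR_{l'})^{-n/2})$. This gives positive subspaces of every dimension, a contradiction.

So the set is finite, or $|p_{j+1}|/|p_j|\to\infty$. By Liouville's theorem $\nabla w=\xi-\sum q_i\nabla\Phi(\cdot-p_i)$ for a constant vector $\xi$. Thus
\[\sum_{i\ne j}q_i\nabla\Phi(p_j-p_i)=\xi\qquad\text{for all }j.\]
In the finite case, summing with weights $q_j$ gives $\xi=0$, and the equation fails at a point of largest norm. In the infinite case, $j\to\infty$ gives $\xi=0$. For large $j$ the terms with $i<j$ then point in nearly the same direction and dominate the others, so the equation fails again.
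\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Apply Lemma \ref{sep} with $\ell=d$. Then $\bar w$ is $O(d)$-Lipschitz, and \eqref{crit} becomes
\begin{equation}\label{chem}
\bar w(p_i)=w_*\big(\mathsf s(q_i/d^n)+o(1)\big).
\end{equation}
Integrating \eqref{weq} gives $C^{-1}\le\sum q_i\le C$. So some $q_i$ is at most $Cd^n$ and some is at least $d^n/C$. For large $A$ it follows that
\begin{equation}\label{anchor}
\min\bar w\le Cw_*,\qquad\max\bar w\ge w_*/C.
\end{equation}
In particular $\bar w=O(d)$. Since $d^2=o(w_*)$, the function $\ell=d\,(\mathsf s^{-1}(\bar w/w_*))^{1/n}$ satisfies the hypotheses of Lemma \ref{sep} with $\Theta=2$. We use this $\ell$ from now on, so that the constants are independent of $A$.

We prove a Harnack inequality for the positive function
\[\tilde w=\bar w+\max\{0,-\min\bar w\}+\mathsf s(2/A)\,w_*.\]
First, $\ell^2\le C\tilde w/\log K$. For $n=2$ this follows from $\mathsf s^{-1}(t)\le\max\{t,2/A\}$ and \eqref{height}. For $n\ge3$ it follows from $d^2=O(w_*/K)$.

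Apply Lemma \ref{stress} to $X/c'$. We have $\tilde c/c'=1+O(d)$, and the contribution of $p_i$ to $w-\bar w$ has $L^1$ norm at most $Cq_i\rho^2\le C\ell(p_i)^{n+2}$. With a star denoting the supremum over balls of radius $Ad$, we get
\begin{equation}\label{harn}
\Big|\int\tilde w\dv X\Big|\le\frac C{\log K}\int\tilde w\,|\nabla X|^*+o(1)\int\tilde w\,|X|^*.
\end{equation}
Taking $X$ fixed shows that $\tilde w/\int\tilde w$ converges weakly to a constant.

Fix $x\in\Si$, let $r=\dist(x,\cdot)$, and put $m(t)=t^{-n}\int\tilde w\,\chi(r/t)$. With $X=\chi(r/t)\,r\partial_r$, \eqref{harn} gives
\[|t\,m'(t)|\le C\big(1/\log K+t\big)\,m(3t)\qquad(Ad\le t\le t_0),\]
where $t_0$ is a small constant. Hence the numbers $m_l=m(4^{-l}t_0)$ satisfy
\[|m_{l+1}-m_l|\le C\big(1/\log K+4^{-l}t_0\big)\,m_{l-1}.\]
By the weak convergence, $m_0$ and $m_1$ are nearly equal and are comparable to $\int\tilde w$. By induction $m_{l-1}\le2m_l$. There are at most $C\log K$ steps down to the scale $Ad$, so the relative errors have bounded sum. Thus all the $m_l$ are comparable to $\int\tilde w$. At the last scale $\tilde w$ oscillates by $O(d^2)=o(\min\tilde w)$. Therefore
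\[\max\tilde w\le C\min\tilde w.\]

As $A\to\infty$ we have $\mathsf s(2/A)\to0$. So for large $A$, \eqref{anchor} gives first $\min\bar w>0$ and then $w_*/C\le\bar w\le Cw_*$. Hence $\ell/d$ and $q_i/d^n$ lie in $[C^{-1},C]$. Lemma \ref{sep} gives the separation and the gradient bounds. On a ball without charges $-\Delta w\ge c/2$, so such a ball has radius at most $Cd$. Thus $\theta$ is uniform. Finally,
\[F_0=\hat f-\tfrac12\ip{c_b}w+\tfrac12\sum q_iw_i(p_i)-\sum e(p_i,q_i)=\hat f+o(1).\qedhere\]
\end{proof}

\section{Proof of the main theorems}\label{s.pf}

\begin{proof}[Proof of Theorems \ref{main} and \ref{nondeg}]
We have an essential family, given by Proposition \ref{exist} or by $\Si$ itself. Let $W$ be the extremal value of $f$. The proof has four parts.

\textbf{Part 1.} Fix $\ve>0$, small in terms of $\delta$. We choose a compact set $D$ of parameters $(y,b)$, a number $W'<W+\ve$ and a disc $\gamma_0:D^j\to D$ with $j\le k+k'$. They will have three properties:
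\begin{itemize}
\item $\hat f\le W+\ve$ on $D$;
\item $\hat f\circ\gamma_0\ge W$, and $\hat f\circ\gamma_0=W+\ve$ on $\partial D^j$;
\item every disc homotopic to $\gamma_0$ relative to $\partial D^j$ meets $\{\hat f\le W'\}$.
\end{itemize}

Suppose that $W$ is a minimum. Take $W+\ve$ to be a regular value of $\hat f$, and let $D$ be a component of $\{\hat f\le W+\ve\}$. This is a compact manifold with nonempty boundary. Since $H_*(D,\partial D;\mathbb Z_2)\ne0$, it does not deform into $\partial D$. So for some $1\le j\le\dim D$ there is a map $\gamma_0:(D^j,\partial D^j)\to(D,\partial D)$ which cannot be deformed into $\partial D$ relative to $\partial D^j$. Choose $W'$ so that $D\cap\{\hat f\ge W'\}$ is a collar of $\partial D$. Let $\hat D=\{\hat f+t^2=W+\ve\}\subset D\times\R$ be the double of $D$.

Suppose that $W$ is a maximum, attained at $y_*$. Choose a compact interval $I\ni y_*$ on which $f\ge W-\ve/2$, with $f<W$ at its ends. Put $D=I\times\{|b|^2\le2\ve\}$ and $W'=W$, and let $\gamma_0$ be the slice over $y_*$. Let $\hat D=S^1\times S^{k'}$ be the product of the doubles of the two factors.

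In both cases $\hat D$ is a closed manifold with a smooth projection to $D$, and $\gamma_0$ lifts to it. We regard $F$ as a function on the bundle of configurations over $\hat D$. It tends to $-\infty$ when two points collide or a charge approaches an end of its range. So its superlevel sets are compact.

\textbf{Part 2.} We claim that, uniformly in $\theta$,
\begin{equation}\label{upper}
F(\theta)\le\hat f(y,b)-\|w\|_{L^1}^2/C+o(1).
\end{equation}
Along any sequence with $d\to0$ we may assume that $y$, $b$ and $\mu$ converge. Then $w$ converges in $L^1$ to $w_\infty=G(c_b-\mu_\infty)$. Truncating $G$ from above and using $\sum q_i^2\to0$, we get
\[\liminf\sum_{i\ne j}q_iq_jG(p_i,p_j)\ge\iint G\,d\mu_\infty\,d\mu_\infty.\]
Hence $\limsup F\le\hat f-\frac12\ip{w_\infty}{\mathcal Lw_\infty}$, where the last term may be infinite. Since $\mathcal L$ is positive on even functions, \eqref{upper} follows.

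Next we lift $\gamma_0$ to a disc of configurations. Trivialize the family $\Si_y$ over $D^j$, and transport to it the $d$-separated set which defined $N$. Let $q_i$ be the integral of $c_b$ over the transported Voronoi cell of $p_i$. As $c_b$ is close to $c$, the ratios $q_i/d^n$ stay in a fixed compact subset of $(0,\infty)$. We now fix $A$ so large that $\beta$ vanishes on this set and Propositions \ref{exact} and \ref{apriori} apply. On this disc $\mu$ converges to $c_b\,d\mathrm{vol}$. By the separation of the points, the Riemann sums in $F_0$ converge. So $F=\hat f+o(1)$ on the disc.

\textbf{Part 3.} By Parts 1 and 2, the min-max value of this disc satisfies
\[W-o(1)\le\mathbf L\le W'+o(1),\]
while $F=W+\ve+o(1)$ on its boundary. Theorem \ref{LS} gives a critical point $\theta$ at level $\mathbf L$ with at most $k+k'$ positive directions. By \eqref{upper}, $\|w\|_{L^1}+|b|\le C\sqrt\ve\le\delta$. By Proposition \ref{apriori}, $\theta$ is $C_1$-uniform and $\hat f(y,b)=\mathbf L+o(1)$. In particular $F=F_0+F_1$ near $\theta$.

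\textbf{Part 4.} We check that $(y,b)$ is interior to $D$. If $W$ is a minimum, this follows from $W'<W+\ve$. If $W$ is a maximum, then $\hat f=W+o(1)$, so $|b|^2\le\ve+o(1)$. Thus $b$ is a free variable, and Proposition \ref{exact} gives $b=o(1)$. Then $f(y)\to W$, so $y$ is interior to $I$.

Over the interior of $D$ the projection is a local diffeomorphism. So $F_0+F_1$ is critical in all variables. For every small $d$, Proposition \ref{exact} now gives a connected embedded $c$-CMC hypersurface $\partial\Omega_d$ with $0<\vol(\Omega_d)=O(h)$. Choose $d\to0$ so that these volumes decrease strictly and $y$ converges. The hypersurfaces are then distinct. The limit of $\Si_y$ is minimal, because $a\to0$. Outside a set of area $o(1)$, $\partial\Omega_d$ is a two-sheeted graph with height and slope $o(1)$. This gives the varifold convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
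Let $\omega_k$ be the volume spectrum, let $W_0$ be the one parameter width, and put $v=\vol(M)$. We use three facts from \cite[Theorem 1.1, Sections 2.3 and 4]{De}:
\begin{itemize}
\item $\omega_k\ge K_0k^{1/(n+1)}$ for some $K_0>0$;
\item $\omega_{k+1}\le\omega_k+W_0$;
\item if $\omega_{k+1}-\omega_k>cv$, there is a $c$-CMC boundary $\partial\Omega$ with optimal regularity and $\omega_k<\ac(\Omega)<\omega_k+2W_0$.
\end{itemize}
Let $c$ be small and $m=\lfloor(K_0/(2cv))^{(n+1)/n}\rfloor$. Among the intervals $[\omega_k,\omega_{k+1}]$ with $k<m$, those of length at most $cv$ have total length at most $mcv\le\frac12K_0m^{1/(n+1)}$. So the others have total length at least
\[\tfrac12K_0m^{1/(n+1)}-\omega_1\ge c^{-1/n}/C.\]
The intervals starting in a given window of length $2W_0$ have total length at most $3W_0$. We can therefore select at least $c^{-1/n}/(3CW_0)$ of the long intervals whose left ends are $2W_0$ apart. They give sets with distinct values of $\ac$, and a hypersurface bounds at most two sets. For the remaining values of $c$ one hypersurface exists by \cite{ZZ,De}, and it suffices to decrease $\gamma$.
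\end{proof}

\end{document}
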